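\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\pos}[1]{\xrightarrow{\,#1\,}}

\title[Reading braids from Lusztig's action]{Reading braids from Lusztig's action on quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
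\subjclass[2020]{Primary 20F36, 17B37; Secondary 20F10, 14M15}
\keywords{Quantum group, Lusztig's automorphisms, Artin group, Garside length, Total positivity}

\begin{document}

\begin{abstract}
We prove that Lusztig's braid group action on the quantum group $U_{v}(\fg)$ is faithful for every finite-dimensional simple Lie algebra $\fg$, and that it remains faithful in the classical limit. For this purpose we attach to a braid finitely many rational functions of one variable, and show that their maximal and minimal degrees determine the braid.
\end{abstract}
\maketitle

\section{Introduction}

The Artin group $\cB$ of a finite-dimensional complex simple Lie algebra $\fg$ acts on the quantum group $U_{v}(\fg)$ through Lusztig's automorphisms $T_{i}$ \cite{lu1}. This action is the source of the Poincar\'e--Birkhoff--Witt bases and of the product formula for the universal $R$-matrix. In this paper we use the Garside structure of $\cB$ to decide whether it is faithful.

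In type $A$ the answer can be extracted from known results. Howe duality relates Lusztig's operators to $R$-matrix representations \cite{tl}. The latter recover the Lawrence--Krammer--Bigelow representation \cite{jk}, which is faithful \cite{big,kra}. Faithfulness is also known for two relatives of Lusztig's action. One is the action by spherical twists on a triangulated category, treated by Khovanov and Seidel in type $A$ \cite{ks} and by Brav and Thomas in types $ADE$ \cite{bt}. The other is the action on the {\em bosonic extension}, treated by Kashiwara, Kim, Oh and Park \cite{kkop}. Both relatives have a $\Z$-indexed family of levels, along which a long braid can spread. The quantum group has only two levels, its positive part and its negative part, so contributions from different levels may cancel. As far as we know, the question for $U_{v}(\fg)$ itself has remained open in general.

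The purpose of this paper is to answer it. We prove that {\em Lusztig's action is faithful for every $\fg$}. In fact its classical limit, the De Concini--Kac--Procesi action on the dual group $G^{*}$, is already faithful (Theorem \ref{theorem:Q}).

The proof rests on a way to read a braid from degrees. For a non-zero rational function $f(q)$, let $M_{q}(f)$ be its degree at $q=\infty$ and let $m_{q}(f)$ be its order at $q=0$. If $f$ is a Laurent polynomial these are its largest and smallest exponents, and we call $M_{q}(f)-m_{q}(f)$ the {\em span} of $f$. Let $N$ be the number of positive roots. We will attach to each $\beta \in \cB$ rational functions $t^{\beta}_{1}(\bq),\ldots,t^{\beta}_{N}(\bq)$ of $q$, and prove that {\em the $2N$ integers}
\[ M_{q}(t^{\beta}_{p}(\bq)), \quad m_{q}(t^{\beta}_{p}(\bq)) \qquad (1\leqslant p \leqslant N) \]
{\em determine $\beta$} (Theorem \ref{theorem:D}). These integers are computed from any word for $\beta$ by piecewise linear formulae. Thus they play, in every Lie type, the role that Dynnikov's coordinates \cite{dyn} play in type $A$.

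Our strategy comes from Ito's paper \cite{ito}, which builds on \cite{iw} and on Bigelow's key lemma \cite{big}. There the Garside length is identified with the range of levels that a braid reaches in an infinite cyclic covering. The level is recorded by a variable, and the terms of extremal degree survive because they all have the same sign. Here we have no punctured disc. We replace its covering by a bi-infinite chain of flags, and we obtain the agreement of signs from total positivity.

The action of $\cB$ on chains of flags is not new. It is based on \cite{de2}, and it appears as an action on Stokes data in \cite{boa}. Goncharov and Shen studied it together with its positivity in \cite{gs}, and Park introduced a version for crystals in \cite{par}. Our length formula for chains, Theorem \ref{theorem:L}, is a classical counterpart of the faithfulness theorem of \cite{kkop}, which we do not use. The main new step is the passage from arbitrary chains to periodic ones, made possible by Lemma \ref{lemma:key}.

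The paper is organized as follows. Section \ref{sec:garside} recalls the Garside structure. In Section \ref{sec:chain} we define the action on chains and a family of Laurent polynomials attached to a braid. In Section \ref{sec:quantum} we recall Lusztig's action and the theorem of De Concini, Kac and Procesi, which connects it with periodic chains. The main results are proved in Section \ref{sec:proof}.

Our argument uses the longest element of the Weyl group throughout, and it does not apply to Kac--Moody algebras of infinite type. We also remark that the module which detects a braid in Corollary \ref{cor:module} is allowed to depend on the braid. It would be interesting to know whether one finite-dimensional module always suffices.

\begin{convention}
We fix the following notation.
\begin{itemize}
\item $G$ is the simply connected complex group with Lie algebra $\fg$, and $B_{\pm}=HU_{\pm}$ are opposite Borel subgroups. We write $\alpha_{i}$, $\alpha_{i}^{\vee}$, $\omega_{i}$ $(i\in I)$ for the simple roots, the simple coroots and the fundamental weights, and put $a_{ij}=\langle \alpha_{j},\alpha_{i}^{\vee}\rangle$.

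\item We fix root homomorphisms $\mathrm{SL}_{2}\to G$, and denote by $x_{i}(c)$, $y_{i}(c)$, $\alpha_{i}^{\vee}(c)$, $\bar{s}_{i}$ the images under the $i$-th one of
\[ \begin{pmatrix}1&c\\0&1\end{pmatrix},\quad \begin{pmatrix}1&0\\c&1\end{pmatrix},\quad \begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix},\quad \begin{pmatrix}0&-1\\1&0\end{pmatrix}. \]
The product of the $\bar{s}_{i}$ along a reduced word for $w$ is denoted $\bar{w}$.

\item $\chi_{i}\colon U_{-}\to \C$ is the homomorphism with $\chi_{i}(y_{j}(c))=\delta_{ij}c$.

\item A {\em flag} is a point of $G/B_{+}$. We put $F_{+}=B_{+}$ and $F_{-}=\bar{w}_{0}B_{+}$, where $w_{0}$ is the longest element of the Weyl group.

\item Elements of $\cB$ are called braids in every type. They act on chains from the {\em right}.

\item The quantum parameter is $v$. The variable $q$ is unrelated to it.
\end{itemize}
\end{convention}

\section{Garside length}
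\label{sec:garside}

We recall the facts about $\cB$ that we need. Proofs can be found in \cite{bs,de1}.

Let $W$ be the Weyl group, with simple reflections $s_{i}$ and length function $\ell$, so that $N=\ell(w_{0})$. We define $i^{*}$ by $w_{0}s_{i}w_{0}=s_{i^{*}}$. The group $\cB$ has generators $[w]$ $(w\in W)$, called {\em simple elements}, and relations
\begin{equation}
\label{eqn:presentation}
[w][w']=[ww'] \qquad \text{whenever } \ell(ww')=\ell(w)+\ell(w').
\end{equation}
We put $\sigma_{i}=[s_{i}]$ and $\Delta=[w_{0}]$. A braid is {\em pure} if its image in $W$ is trivial, and {\em positive} if it lies in the monoid $\cB^{+}$ generated by the $\sigma_{i}$. Two positive words represent the same braid if and only if they are connected by braid relations.

We write $\beta \preccurlyeq \beta'$ if $\beta^{-1}\beta'\in \cB^{+}$. This makes $\cB$ a lattice, with meet $\wedge$ and join $\vee$. Every braid lies between two powers of $\Delta$, and we put
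\[ \sup(\beta)=\min\{k\in \Z \mid \beta \preccurlyeq \Delta^{k}\}. \]
For a positive braid this is the {\em Garside length}, the least number of simple elements whose product is $\beta$.

\begin{proposition}[\cite{bs,de1}]
\label{prop:garside}
\mbox{}
\begin{enumerate}
\item If $\beta\in \cB^{+}$ and $\beta_{j}=\beta\wedge\Delta^{j}$, then $\beta_{j-1}^{-1}\beta_{j}$ is simple for every $j\geqslant 1$.
\item $\cB$ is torsion-free. Its center $Z$ is infinite cyclic and contains $\Delta^{2}$.
\end{enumerate}
\end{proposition}

We will also use the following fact about normal subgroups.

\begin{lemma}
\label{lemma:normal}
An abelian normal subgroup $K$ of $\cB$ with $K\cap \langle \Delta^{2}\rangle=1$ is trivial.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:garside} (2) we have $K\cap Z=1$. In rank one $\cB=Z$ and we are done. In higher rank $\cB/Z$ is acylindrically hyperbolic \cite{cw}. Every infinite normal subgroup of such a group is acylindrically hyperbolic \cite[Corollary 1.5]{osi}, hence non-abelian. So $K$ is finite, and it is trivial because $\cB$ is torsion-free.
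\end{proof}

\section{Chains of flags}
\label{sec:chain}

In this section we construct the objects which replace the infinite cyclic covering.

\subsection{The action on chains}

By a {\em $W$-space} we mean a set with a binary relation $\pos{w}$ for each $w\in W$, subject to two conditions. The relation $\pos{1}$ is equality. If $\ell(ww')=\ell(w)+\ell(w')$, then $a\pos{ww'}c$ holds if and only if there is an element $b$ with $a\pos{w}b\pos{w'}c$, and this $b$ is unique. A {\em chain} is a sequence $\ba=(a_{k})_{k\in\Z}$ with $a_{k}\pos{w_{0}}a_{k+1}$ for all $k$.

For $w\in W$ put $w_{(k)}=w_{0}^{k}ww_{0}^{-k}$. Given a chain $\ba$, let $\ba[w]=(b_{k})_{k\in\Z}$ be the sequence defined by
\[ a_{k}\pos{w_{(k)}} b_{k} \pos{w_{(k)}^{-1}w_{0}} a_{k+1}. \]

\begin{lemma}
\label{lemma:action}
This rule defines a right action of $\cB$ on the set of chains, and $(\ba\Delta)_{k}=a_{k+1}$.
\end{lemma}
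\begin{proof}
We have $w_{(k)}^{-1}w_{0}\cdot w_{(k+1)}=w_{0}$ and the lengths add, so $\ba[w]$ is a chain. Suppose that $\ell(ww')=\ell(w)+\ell(w')$, and let $\ba[ww']=(c_{k})$. By uniqueness, the factorization of $a_{k}\pos{w_{0}}a_{k+1}$ through $c_{k}$ passes through $b_{k}$. So $b_{k}\pos{w_{0}}b_{k+1}$ factors as
\[ b_{k}\pos{w'_{(k)}}c_{k}\longrightarrow a_{k+1}\longrightarrow b_{k+1}, \]
which shows $(\ba[w])[w']=\ba[ww']$. Clearly $\Delta$ acts as the shift. Each $[w]$ is both a left and a right divisor of $\Delta$, so it acts bijectively. The lemma follows from (\ref{eqn:presentation}).
\end{proof}

We write $a(\beta)=(\ba\beta)_{0}$. Then
\begin{equation}
\label{eqn:vertex}
a(\beta\Delta^{k})=(\ba\beta)_{k}, \qquad a(\beta)\pos{w}a(\beta[w]).
\end{equation}
If $1\preccurlyeq\beta\preccurlyeq\Delta^{k}$, then $\beta$ is a product of $k$ simple elements, so $a(\beta)$ depends only on $a_{0},\ldots,a_{k}$. A map of $W$-spaces which preserves the relations commutes with the action.

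The Bruhat decomposition provides two examples. The first is $G/B_{+}$, where $gB_{+}\pos{w}g'B_{+}$ means $g^{-1}g'\in B_{+}\bar{w}B_{+}$. The second is $G$, where $g\pos{w}g'$ means that $g^{-1}g'$ lies in
\[ X_{w}=(U_{+}\cap \bar{w}U_{-}\bar{w}^{-1})\bar{w}. \]
Thus $X_{s_{i}}=x_{i}(\C)\bar{s}_{i}$ and $X_{w_{0}}=U_{+}\bar{w}_{0}$. When lengths add, the multiplication $X_{w}\times X_{w'}\to X_{ww'}$ is an isomorphism of varieties. Hence for a chain $\bg$ in $G$, the element $g(\beta)$ is a regular function of finitely many of the $g_{k}$. Left translations by $G$ preserve the relations in both examples, and so does the projection $G\to G/B_{+}$.

\subsection{Positive chains}

A rational function is called {\em subtraction-free} if it is a quotient of two non-zero polynomials with positive real coefficients.

\begin{theorem}[Lusztig {\cite[Section 2]{lu2}}, Berenstein--Zelevinsky {\cite[Theorem 3.1]{bz}}]
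\label{theorem:positive}
Let $(j_{1},\ldots,j_{l})$ be a reduced word for $w$.
\begin{enumerate}
\item The map $(c_{1},\ldots,c_{l})\mapsto y_{j_{1}}(c_{1})\cdots y_{j_{l}}(c_{l})$ is injective on $\R_{>0}^{l}$, and its image $Y_{w}$ depends only on $w$.
\item The parameters of an element of $Y_{w}$ for one reduced word are subtraction-free functions of its parameters for any other.
\item $Y_{s_{i}}Y_{w}=Y_{w'}$, where $w'$ is the longer of $w$ and $s_{i}w$.
\end{enumerate}
\end{theorem}

By (1), the group $U_{-}(\R)$ is a $W$-space in which $n\pos{w}n'$ means $n^{-1}n'\in Y_{w}$. We call its chains {\em positive chains}. The identity
\begin{equation}
\label{eqn:y}
y_{i}(c)=x_{i}(c^{-1})\,\alpha_{i}^{\vee}(c)^{-1}\,\bar{s}_{i}\,x_{i}(c^{-1}) \qquad (c\in\C^{*})
\end{equation}
shows that the product in (1) lies in $B_{+}\bar{w}B_{+}$ for all non-zero complex parameters. In particular the sets $Y_{w}$ are disjoint, and the injection $n\mapsto nB_{+}$ preserves the relations.

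Fix a reduced word $(i_{1},\ldots,i_{N})$ for $w_{0}$, and extend it to all $p\in\Z$ by $i_{p+N}=i_{p}^{*}$. The {\em parameters} of a positive chain $\bn$ are the positive numbers $\bt=(t_{p})_{p\in\Z}$ defined by
\begin{equation}
\label{eqn:parameter}
n_{k}^{-1}n_{k+1}=y_{i_{kN+1}}(t_{kN+1})\cdots y_{i_{kN+N}}(t_{kN+N}).
\end{equation}
They determine $\bn$ up to left translation. From now on $\bn$ denotes the positive chain with parameters $\bt$ and $n_{0}=1$, and $\bt^{\beta}=(t_{p}^{\beta})_{p\in\Z}$ denotes the parameters of $\bn\beta$.

By Theorem \ref{theorem:positive} (2), each $t_{p}^{\sigma_{i}}$ is a subtraction-free function of finitely many of the $t_{r}$. Since $\Delta^{-2}$ only shifts the index by $2N$, the same holds for every $t_{p}^{\beta}$.

We call a pair $(\beta,i)\in\cB\times I$ an {\em edge of type $i$}, from $\beta$ to $\beta\sigma_{i}$. By (\ref{eqn:vertex}) we have
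\[ n(\beta\sigma_{i})=n(\beta)\,y_{i}(t(\beta,i)), \]
and the {\em edge parameter} $t(\beta,i)$ is again a subtraction-free function of $\bt$. A {\em positive path} is a sequence of consecutive edges. For example, the word $(i_{p})$ defines a positive path through all the $\Delta^{k}$, and its edge parameters are the $t_{p}$. If $\beta\preccurlyeq\beta'$, then
\begin{equation}
\label{eqn:mass}
\chi_{i}\big(n(\beta)^{-1}n(\beta')\big)=\sum t(\eta,i),
\end{equation}
where the sum runs over the edges $(\eta,i)$ of type $i$ in any positive path from $\beta$ to $\beta'$. For $\beta\in\cB^{+}$ we put $C_{i}^{\beta}=\chi_{i}(n(\beta))$. By (\ref{eqn:mass}) it is either zero or subtraction-free.

Given integers $d=(d_{p})_{p\in\Z}$, let $M_{d}(P)$ and $m_{d}(P)$ be the largest and the smallest degree of a monomial of a non-zero polynomial $P$, when $t_{p}$ has degree $d_{p}$. Both are additive under products, so they extend to non-zero rational functions. The next lemma is our substitute for Bigelow's key lemma.

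\begin{lemma}
\label{lemma:cancel}
Let $f(\bt)$ be subtraction-free, and let $\bu=(u_{p})_{p\in\Z}$ be subtraction-free functions of $q$. Then $f(\bu)$ is subtraction-free, and
\[ M_{q}(f(\bu))=M_{d}(f), \qquad m_{q}(f(\bu))=m_{e}(f), \]
where $d_{p}=M_{q}(u_{p})$ and $e_{p}=m_{q}(u_{p})$.
\end{lemma}
\begin{proof}
It suffices to treat a polynomial $f$ with positive coefficients. Each of its terms becomes a function of $q$ whose leading coefficients at $\infty$ and at $0$ are positive. Hence the terms of extremal degree cannot cancel.
\end{proof}

\subsection{Laurent polynomials attached to a braid}

We lift the chain of flags $F_{k}=n_{k}B_{+}$ to a chain $\bg$ in $G$ such that $g_{k}F_{-}=F_{k-1}$ and $g_{k}F_{+}=F_{k}$. Recall that $u\mapsto uF_{-}$ is an isomorphism from $U_{+}$ onto the variety of flags opposite to $F_{+}$. Let $g_{0}$ be the element of $U_{+}$ with $g_{0}F_{-}=F_{-1}$. Going upwards and downwards from $k=0$, put
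\[ g_{k+1}=g_{k}u\bar{w}_{0}, \qquad g_{k-1}=g_{k}\bar{w}_{0}^{-1}u', \]
where $u,u'\in U_{+}$ are determined by $g_{k+1}F_{+}=F_{k+1}$ and $g_{k-1}F_{-}=F_{k-2}$.

The chains $\bg$ and $\bn$ lie over the same chain of flags, so $g(\beta)B_{+}=n(\beta)B_{+}$ for all $\beta$. We define $\gamma_{\beta}\in H$ and $A_{i}^{\beta}=A_{i}^{\beta}(\bt)$ by
\[ g(\beta)\in n(\beta)\,\gamma_{\beta}\,U_{+}, \qquad A_{i}^{\beta}=\omega_{i}(\gamma_{\beta}). \]
Let $\phi_{i}$ be the matrix coefficient of the highest weight vector in the $i$-th fundamental representation. It is the regular function on $G$ with $\phi_{i}(u_{-}hu_{+})=\omega_{i}(h)$ for $u_{\pm}\in U_{\pm}$ and $h\in H$. Thus $A_{i}^{\beta}=\phi_{i}(g(\beta))$.

\begin{lemma}
\label{lemma:A}
\mbox{}
\begin{enumerate}
\item $\gamma_{1}=1$ and $\gamma_{\beta\sigma_{i}}=s_{i}(\gamma_{\beta})\,\alpha_{i}^{\vee}(t(\beta,i))^{-1}$.
\item $A_{i}^{\beta}$ is subtraction-free, and it is a Laurent polynomial in finitely many $t_{p}$.
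\item If $\beta'$ is pure, then $A_{i}^{\beta\beta'}(\bt)=A_{i}^{\beta}(\bt)\,A_{i}^{\beta'}(\bt^{\beta})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $t=t(\beta,i)$ and $z=n(\beta)^{-1}g(\beta\sigma_{i})$. Since $g(\beta\sigma_{i})\in g(\beta)X_{s_{i}}$, we have $z\in U_{+}\gamma_{\beta}\bar{s}_{i}$. On the other hand $z\in y_{i}(t)\gamma_{\beta\sigma_{i}}U_{+}$, and by (\ref{eqn:y}) this set is contained in $U_{+}\alpha_{i}^{\vee}(t)^{-1}\bar{s}_{i}\gamma_{\beta\sigma_{i}}U_{+}$. A double coset of $U_{+}$ contains exactly one element of the normalizer of $H$. So $\gamma_{\beta}\bar{s}_{i}=\alpha_{i}^{\vee}(t)^{-1}\bar{s}_{i}\gamma_{\beta\sigma_{i}}$, which is the assertion.

(2) By (1), $A_{i}^{\beta}$ is a Laurent monomial in edge parameters, so it is subtraction-free. The formula (\ref{eqn:parameter}) defines a chain of flags for arbitrary $t_{p}\in\C^{*}$, and the construction of $\bg$ applies to it. Each $g_{k}$ is then a regular function of finitely many $t_{p}\in\C^{*}$. Hence so are $g(\beta)$ and $\phi_{i}(g(\beta))$.

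(3) Let $w$ be the image of an arbitrary braid $\beta'$ in $W$. By (1) and induction on the length of a word for $\beta'$, we get $\gamma_{\beta\beta'}(\bt)=w^{-1}(\gamma_{\beta}(\bt))\,\gamma_{\beta'}(\bt^{\beta})$. Now take $w=1$.
\end{proof}

For example, in type $A_{2}$ with $(i_{1},i_{2},i_{3})=(1,2,1)$ one finds
\[ A_{1}^{\sigma_{1}}=\frac{1}{t_{1}}, \qquad A_{2}^{\sigma_{2}}=\frac{t_{1}+t_{3}}{t_{2}t_{3}}, \qquad A_{1}^{\sigma_{1}^{2}}=\frac{t_{1}(t_{2}+t_{4})}{t_{3}t_{4}}. \]

\section{Lusztig's action}
\label{sec:quantum}

In this section we recall Lusztig's action and express its classical limit in terms of chains of flags.

\subsection{The quantum group and its automorphisms}

Let $U_{v}(\fg)$ be the quantum group over $\C(v)$, with generators $\mathsf{E}_{i}$, $\mathsf{F}_{i}$ $(i\in I)$ and $\mathsf{K}_{\lambda}$, where $\lambda$ runs over the weight lattice. We put $\mathsf{K}_{i}=\mathsf{K}_{\alpha_{i}}$ and $v_{i}=v^{(\alpha_{i},\alpha_{i})/2}$. We normalize Lusztig's automorphisms $T_{i}$ as in \cite[Chapter 8]{jan}, so that
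\[ T_{i}(\mathsf{E}_{i})=-\mathsf{F}_{i}\mathsf{K}_{i}, \qquad T_{i}(\mathsf{F}_{i})=-\mathsf{K}_{i}^{-1}\mathsf{E}_{i}, \qquad T_{i}(\mathsf{K}_{\lambda})=\mathsf{K}_{s_{i}\lambda}. \]
They satisfy the braid relations, and so define automorphisms $T_{\beta}$ $(\beta\in\cB)$. A braid which fixes every $\mathsf{K}_{i}$ is pure and fixes every $\mathsf{K}_{\lambda}$. Hence the kernel of the action does not change if we use the root lattice instead of the weight lattice.

If $w\alpha_{i}=\alpha_{j}$, then $T_{[w]}$ sends $\mathsf{E}_{i}$ to $\mathsf{E}_{j}$ and $\mathsf{F}_{i}$ to $\mathsf{F}_{j}$ (see \cite[8.20]{jan}). Taking $w=s_{i^{*}}w_{0}$ we get $T_{\Delta}(\mathsf{E}_{i})=-\mathsf{F}_{i^{*}}\mathsf{K}_{i^{*}}$ and $T_{\Delta}(\mathsf{F}_{i})=-\mathsf{K}_{i^{*}}^{-1}\mathsf{E}_{i^{*}}$. Therefore
\begin{equation}
\label{eqn:center}
T_{\Delta^{2k}}(\mathsf{E}_{i})=\mathsf{K}_{i}^{-k}\,\mathsf{E}_{i}\,\mathsf{K}_{i}^{-k} \qquad (k\in\Z).
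\end{equation}

\subsection{The theorem of De Concini, Kac and Procesi}

The {\em dual group} is the irreducible variety
\[ G^{*}=\{(u_{-}h^{-1},hu_{+}) \mid u_{\pm}\in U_{\pm},\ h\in H\}\subset B_{-}\times B_{+}. \]
The map $\pi(b_{-},b_{+})=b_{-}^{-1}b_{+}$ sends it onto the big cell $G^{0}=U_{-}HU_{+}$. For $Q=u_{-}hu_{+}\in G^{0}$ we put
\[ c_{i}(Q)=y_{i}(\chi_{i}(u_{-}))\,\bar{s}_{i}, \qquad \rho_{i}(Q)=c_{i}(Q)^{-1}\,Q\,c_{i}(Q). \]

\begin{theorem}[{\cite[Section 7.5]{dkp}, \cite[Section 12]{dp}; see also \cite{boa}}]
\label{theorem:DKP}
There is a $\C[v^{\pm1}]$-subalgebra $\mathcal{A}$ of $U_{v}(\fg)$ with the following properties.
\begin{enumerate}
\item $\mathcal{A}$ is stable under all $T_{i}^{\pm1}$, and $\mathcal{A}/(v-1)\mathcal{A}$ is the ring $\C[G^{*}]$ of regular functions on $G^{*}$.
\item $\mathcal{A}$ contains $\mathsf{K}_{i}^{\pm1}$ and $(v_{i}-v_{i}^{-1})\mathsf{E}_{i}$. In $\C[G^{*}]$ the former are non-constant and the latter is non-zero.
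\item For one choice of the sign $\epsilon=\pm1$, the automorphisms $\tau_{i}$ of $G^{*}$ induced by the $T_{i}^{\epsilon}$ have the property that $\pi(\tau_{i}(b))$ is $H$-conjugate to $\rho_{i}(\pi(b))$, for all $i\in I$ and $b\in G^{*}$.
\end{enumerate}
\end{theorem}

The sign and the conjugation by $H$ absorb the differences among the conventions in the literature. We let $\cB$ act on $G^{*}$ from the right by $b\sigma_{i}=\tau_{i}(b)$. This is the classical limit of Lusztig's action, composed with the automorphism $\sigma_{i}\mapsto\sigma_{i}^{\epsilon}$ of $\cB$.

A {\em periodic chain} is a pair $(Q,\bF)$, where $Q\in G$ and $\bF$ is a chain of flags with $F_{k+2}=QF_{k}$ for all $k$. The group $G$ acts on periodic chains by $g(Q,\bF)=(gQg^{-1},g\bF)$. Since $\Delta^{2}$ is central, $\cB$ acts by $(Q,\bF)\beta=(Q,\bF\beta)$, and the two actions commute.

For $Q\in G^{0}$ let $\bF(Q)$ be the chain with $F_{2k}=Q^{k}F_{+}$ and $F_{2k+1}=Q^{k}F_{-}$. The pairs $(Q,\bF(Q))$ are exactly the periodic chains with $F_{0}=F_{+}$ and $F_{1}=F_{-}$. Every $G$-orbit of periodic chains contains one of them, because $G$ is transitive on pairs of opposite flags.

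\begin{corollary}
\label{cor:periodic}
A braid which acts trivially on $G^{*}$ preserves every $G$-orbit of periodic chains.
\end{corollary}
\begin{proof}
Let $Q=u_{-}hu_{+}$, $c=c_{i}(Q)$ and $\bF'=\bF(Q)\sigma_{i}$. We have $F'_{0}=\bar{s}_{i}F_{+}=cF_{+}$. The flags of $\bF(Q)$ with indices $1$ and $2$ are $u_{-}F_{-}$ and $u_{-}F_{+}$, so $F'_{1}=u_{-}\bar{s}_{i}F_{-}$. This is equal to $cF_{-}$, because
\[ c^{-1}u_{-}\bar{s}_{i}\in \bar{s}_{i}^{-1}(\ker\chi_{i})\,\bar{s}_{i}\subset U_{-}. \]
Hence $(Q,\bF(Q))\sigma_{i}=c\,(\rho_{i}(Q),\bF(\rho_{i}(Q)))$. Conjugating $Q$ by an element of $H$ does not change the $G$-orbit of $(Q,\bF(Q))$. So by Theorem \ref{theorem:DKP} (3), the map which sends $b\in G^{*}$ to the $G$-orbit of $(\pi(b),\bF(\pi(b)))$ is $\cB$-equivariant. It is surjective, and the corollary follows.
\end{proof}

\section{The faithfulness theorems}
\label{sec:proof}

We now specialize the parameters to
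\[ \bq=(q^{p})_{p\in\Z}. \]
We first find what a polynomial $A_{i}^{\beta}$ can look like when this specialization has span zero. We then show that the $A_{i}^{\beta}$ detect the Garside length, and combine the two results.

\subsection{Preliminary computations}

For $r\geqslant1$ let $\Theta_{r}$ be the differential operator
\[ \Theta_{r}=-t_{r}\frac{\partial}{\partial t_{r}}-\sum_{p>r}a_{i_{r}i_{p}}\,t_{p}\frac{\partial}{\partial t_{p}}. \]
The deformation used in the next proof is the geometric crystal action of Berenstein and Kazhdan \cite{bk}.

\begin{lemma}
\label{lemma:diff}
For $\beta\in\cB^{+}$ and $i,j\in I$ we have
\begin{equation}
\label{eqn:diff}
\sum_{r\geqslant1,\ i_{r}=j}t_{r}\,\Theta_{r}A_{i}^{\beta}=\delta_{ij}\,C_{i}^{\beta}A_{i}^{\beta}.
\end{equation}
\end{lemma}
\begin{proof}
Let $c\geqslant0$. We move $x_{j}(c)$ to the right through $y_{i_{1}}(t_{1})y_{i_{2}}(t_{2})\cdots$. It commutes with $y_{l}(t)$ for $l\neq j$, and
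\begin{align*}
x_{j}(c)\,y_{j}(t)&=y_{j}\Big(\frac{t}{1+ct}\Big)\,\alpha_{j}^{\vee}(1+ct)\,x_{j}\Big(\frac{c}{1+ct}\Big),\\
\alpha_{j}^{\vee}(a)\,y_{l}(t)&=y_{l}(a^{-a_{jl}}t)\,\alpha_{j}^{\vee}(a).
\end{align*}
We obtain positive numbers $t'_{p}$ $(p\geqslant1)$, depending rationally on $c$, such that
\[ x_{j}(c)\,y_{i_{1}}(t_{1})\cdots y_{i_{p}}(t_{p})B_{+}=y_{i_{1}}(t'_{1})\cdots y_{i_{p}}(t'_{p})B_{+} \]
for all $p$. They satisfy
\begin{equation}
\label{eqn:field}
\frac{d}{dc}\log t'_{p}\,\Big|_{c=0}=-\delta_{ji_{p}}t_{p}-\sum_{1\leqslant r<p,\ i_{r}=j}a_{ji_{p}}t_{r}.
\end{equation}
Put $t'_{p}=t_{p}$ for $p\leqslant0$, and let $\bn'$ be the positive chain with parameters $\bt'$ and $n'_{0}=1$.

The chains $x_{j}(c)\bg$ and $\bn'$ define the same flags for all indices $k\geqslant0$. So for every positive braid $\eta$ there is an element $\gamma'_{\eta}\in H$ with $x_{j}(c)g(\eta)\in n'(\eta)\gamma'_{\eta}U_{+}$, and $\gamma'_{1}=1$. The proof of Lemma \ref{lemma:A} (1) applies to $\gamma'_{\eta}$ without change, and shows that $\gamma'_{\eta}=\gamma_{\eta}(\bt')$. Hence
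\[ A_{i}^{\beta}(\bt')=\phi_{i}\big(x_{j}(c)g(\beta)\big)=\phi_{i}\big(x_{j}(c)n(\beta)\big)\,A_{i}^{\beta}(\bt). \]
For $u\in U_{-}$ we have $\phi_{i}(x_{j}(c)u)=1+\delta_{ij}\,c\,\chi_{i}(u)$. Indeed, write $u=u'y_{j}(\chi_{j}(u))$ with $u'\in\ker\chi_{j}$. The element $x_{j}(c)$ normalizes $\ker\chi_{j}$, so the formula follows from the first identity above. Thus
\[ A_{i}^{\beta}(\bt')=\big(1+\delta_{ij}\,c\,C_{i}^{\beta}(\bt)\big)A_{i}^{\beta}(\bt). \]
Differentiating at $c=0$ and using (\ref{eqn:field}) gives (\ref{eqn:diff}).
\end{proof}

\begin{lemma}
\label{lemma:key}
Let $\beta\in\cB^{+}$, and suppose that the Laurent polynomial $A_{i}^{\beta}(\bq)$ has span zero. If $A_{i}^{\beta}$ is not constant, let $t_{r}$ be the variable of largest index that it involves. Then $C_{i}^{\beta}\neq0$ and
\[ r=M_{q}\big(C_{i}^{\beta}(\bq)\big). \]
\end{lemma}
\begin{proof}
Write $A=A_{i}^{\beta}$ and give $t_{p}$ the degree $d_{p}=p$. By Lemma \ref{lemma:A} (2) and Lemma \ref{lemma:cancel} we have $M_{d}(A)=m_{d}(A)$. So $A$ is a homogeneous Laurent polynomial, say of degree $D$. Since $\beta$ is positive, Lemma \ref{lemma:A} (1) shows that $A$ involves only variables of positive index.

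Each $t_{p}\Theta_{p}A$ is homogeneous of degree $D+p$. It vanishes for $p>r$, while $\Theta_{r}A=-t_{r}\,\partial A/\partial t_{r}\neq0$. So for $j=i_{r}$ the left side of (\ref{eqn:diff}) is non-zero, and its maximal degree is $D+r$. It follows that $j=i$, $C_{i}^{\beta}\neq0$ and $M_{d}(C_{i}^{\beta})=r$. Since $C_{i}^{\beta}$ is subtraction-free, Lemma \ref{lemma:cancel} finishes the proof.
\end{proof}

\subsection{Garside length formula for chains}

\begin{theorem}
\label{theorem:L}
Let $\beta\in\cB^{+}$. Then $\sup(\beta)$ is the least integer $k\geqslant0$ such that none of the Laurent polynomials $A_{i}^{\beta}$ $(i\in I)$ involves a variable $t_{p}$ with $p>kN$.
\end{theorem}
\begin{proof}
Let $k=\sup(\beta)$. The edge parameters on a positive path from $1$ to $\beta$ depend only on $n_{0},\ldots,n_{k}$. So by Lemma \ref{lemma:A} (1) the $A_{i}^{\beta}$ involve only $t_{1},\ldots,t_{kN}$. It remains to show, for $k\geqslant1$, that $\gamma_{\beta}$ depends on $\varepsilon>0$ when we put
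\[ t_{p}=1 \quad (p\leqslant(k-1)N), \qquad t_{p}=\varepsilon \quad (p>(k-1)N). \]

Every edge lies on a positive path from $\Delta^{-l}$ to $\Delta^{l}$ for some $l$. By (\ref{eqn:mass}) its parameter is therefore bounded as $\varepsilon\to0$. Being rational in $\varepsilon$, it has a non-negative limit. We say that the edge {\em survives} if this limit is positive, and that a positive path survives if all its edges do.

{\em Step 1. Rank two.} Let $\eta\in\cB$ and $i\neq j$. Let $w_{ij}$ be the longest element of $\langle s_{i},s_{j}\rangle$, so that $\sigma_{i}\vee\sigma_{j}=[w_{ij}]$. There are two positive paths from $\eta$ to $\eta[w_{ij}]$. Each of them expresses
\[ u=\lim_{\varepsilon\to0}\,n(\eta)^{-1}n(\eta[w_{ij}]) \]
as a product of $\ell(w_{ij})$ factors $y_{i}(c)$, $y_{j}(c)$ with $c\geqslant0$. By Theorem \ref{theorem:positive} (3), $u$ lies in $Y_{w}$ for a unique $w\in\langle s_{i},s_{j}\rangle$, and either path survives if and only if $w=w_{ij}$. Moreover, if the edge $(\eta,i)$ survives then $\ell(s_{i}w)<\ell(w)$, and likewise for $j$. This has two consequences.
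\begin{enumerate}
\item[(a)] If one of the two paths survives, so does the other.
\item[(b)] If the edges $(\eta,i)$ and $(\eta,j)$ survive, so do both paths.
\end{enumerate}
By (a), the survival of a positive path depends only on its endpoints. We say that a positive braid $\xi$ {\em survives at $\eta$} if the positive paths from $\eta$ to $\eta\xi$ survive.

{\em Step 2. If $\xi$ and $\xi'$ survive at $\eta$, then so does $\xi\vee\xi'$.} We argue by induction on the word length of $\xi\vee\xi'$, for all $\eta$ at once. We may assume that $\xi,\xi'\neq1$. If both begin with the same letter $\sigma_{i}$, we remove it and apply the induction hypothesis at $\eta\sigma_{i}$. Otherwise they begin with different letters $\sigma_{i}$ and $\sigma_{j}$, and $\zeta=\sigma_{i}\vee\sigma_{j}$ survives at $\eta$ by (b). In each of the pairs
\[ (\xi,\zeta), \qquad (\xi',\zeta), \qquad (\xi\vee\zeta,\ \xi'\vee\zeta) \]
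the two braids have a common first letter, and their join is a prefix of $\xi\vee\xi'$. Applying the previous case to these pairs in turn, we see that $\xi\vee\xi'$ survives at $\eta$.

{\em Step 3. Conclusion.} The braid $\Delta^{k-1}$ survives at $1$. No edge starting at $\Delta^{k-1}$ survives, because by (\ref{eqn:mass}) its parameter is at most $N\varepsilon$. As $\beta\vee\Delta^{k-1}\neq\Delta^{k-1}$, Step 2 shows that $\beta$ does not survive at $1$. On the other hand $\beta'=\beta\wedge\Delta^{k-1}$ survives at $1$, being a prefix of $\Delta^{k-1}$.

By Proposition \ref{prop:garside} (1) we can write $\beta=\beta'\sigma_{j_{1}}\cdots\sigma_{j_{l}}$ with a reduced word $(j_{1},\ldots,j_{l})$. Let $\nu_{1},\ldots,\nu_{l}\geqslant0$ be the orders of vanishing at $\varepsilon=0$ of the parameters of these last $l$ edges. They are not all zero. By Lemma \ref{lemma:A} (1), the order of $\gamma_{\beta}$ at $\varepsilon=0$ is the cocharacter
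\[ -\sum_{a=1}^{l}\nu_{a}\,s_{j_{l}}\cdots s_{j_{a+1}}(\alpha_{j_{a}}^{\vee}). \]
All the coroots in this sum are positive, since the word is reduced. So the sum is non-zero, and $\gamma_{\beta}$ depends on $\varepsilon$.
\end{proof}

\subsection{Reading a braid from its degrees}

\begin{theorem}
\label{theorem:D}
The map $\cB\to\Z^{2N}$ given by
\[ \beta\longmapsto\Big(M_{q}\big(t_{p}^{\beta}(\bq)\big),\ m_{q}\big(t_{p}^{\beta}(\bq)\big)\Big)_{1\leqslant p\leqslant N} \]
is injective.
\end{theorem}
\begin{proof}
The map $\bt\mapsto\bt^{\beta}$ commutes with the shift $p\mapsto p+N$, because $y_{i}(c)\mapsto y_{i^{*}}(c)$ defines an automorphism of $U_{-}$. It also commutes with multiplying all the $t_{p}$ by one positive number, as we see by conjugating with an element of $H$. Therefore
\[ t_{p+N}^{\beta}(\bq)=q^{N}t_{p}^{\beta}(\bq), \]
and the $2N$ integers in the statement determine the two degrees of $t_{p}^{\beta}(\bq)$ for all $p\in\Z$. By Lemma \ref{lemma:cancel}, the degrees attached to $\beta\beta'$ are determined by $\beta'$ and the degrees attached to $\beta$. It follows that
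\[ S=\big\{\beta\in\cB \;\big|\; M_{q}(t_{p}^{\beta}(\bq))=m_{q}(t_{p}^{\beta}(\bq))=p \ \text{ for all } p\in\Z\big\} \]
is a subgroup, and that it suffices to prove $S=1$. Since $\cB$ is torsion-free and $W$ is finite, it is enough to prove that the group $S_{0}$ of pure braids in $S$ is trivial.

Let $e_{i}(\beta)\geqslant0$ be the span of the Laurent polynomial $A_{i}^{\beta}(\bq)$. If $\beta\in S$ and $\beta'$ is pure, then Lemma \ref{lemma:A} (3) and Lemma \ref{lemma:cancel} give
\begin{equation}
\label{eqn:span}
e_{i}(\beta\beta')=e_{i}(\beta)+e_{i}(\beta').
\end{equation}
So $e_{i}$ restricts to a homomorphism $S_{0}\to\Z$ with non-negative values. Hence it vanishes on $S_{0}$.

Let $\beta\in S_{0}$. Choose $k\geqslant0$ with $\Delta^{-2k}\preccurlyeq\beta\preccurlyeq\Delta^{2k}$, and put $\eta=\beta\Delta^{2k}\in\cB^{+}$. By Lemma \ref{lemma:A} (1), $A_{i}^{\Delta^{2k}}$ is a Laurent monomial in the $t_{p}$. So (\ref{eqn:span}) gives $e_{i}(\eta)=0$ for all $i$.

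We have $\beta\Delta^{-2k}\preccurlyeq1\preccurlyeq\beta\Delta^{2k}$. Hence (\ref{eqn:mass}) and (\ref{eqn:vertex}) show that, for positive real parameters,
\[ 0\leqslant C_{i}^{\eta}\leqslant\chi_{i}\big(n(\beta\Delta^{-2k})^{-1}n(\beta\Delta^{2k})\big)=\sum_{-2kN<p\leqslant2kN,\ i_{p}=i}t_{p}^{\beta}. \]
We put $\bt=\bq$ and let $q\to\infty$. Since $\beta\in S$, we get $M_{q}(C_{i}^{\eta}(\bq))\leqslant2kN$ whenever $C_{i}^{\eta}\neq0$. By Lemma \ref{lemma:key}, no $A_{i}^{\eta}$ involves a variable $t_{p}$ with $p>2kN$. By Theorem \ref{theorem:L} this means $\sup(\eta)\leqslant2k$, that is, $\beta\preccurlyeq1$.

The same argument applies to $\beta^{-1}\in S_{0}$. So both $\beta$ and $\beta^{-1}$ are positive, and $\beta=1$.
\end{proof}

\begin{example}
In type $A_{2}$, take $(i_{1},i_{2},i_{3})=(1,2,1)$. The change of reduced word is
\[ y_{1}(t_{1})y_{2}(t_{2})y_{1}(t_{3})=y_{2}\Big(\frac{t_{2}t_{3}}{t_{1}+t_{3}}\Big)\,y_{1}(t_{1}+t_{3})\,y_{2}\Big(\frac{t_{1}t_{2}}{t_{1}+t_{3}}\Big). \]
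So the triple of maximal degrees is obtained from $(1,2,3)$ by the rules
\begin{align*}
(a,b,c)\,\sigma_{1}&=(a+c+3-\mu,\ \mu,\ b+c-\mu), & \mu&=\max\{b,a+3\},\\
(a,b,c)\,\sigma_{2}&=(\mu,\ a+b-\mu,\ b+c+3-\mu), & \mu&=\max\{a,c\}.
\end{align*}
For instance, both $\sigma_{1}\sigma_{2}\sigma_{1}$ and $\sigma_{2}\sigma_{1}\sigma_{2}$ give $(5,6,3)$. The minimal degrees obey the same rules with $\min$ in place of $\max$.
\end{example}

\subsection{Faithfulness of Lusztig's action}

The chain with parameters $\bq$ is periodic. This allows us to transfer Theorem \ref{theorem:D} to the quantum group.

\begin{theorem}
\label{theorem:Q}
Let $\fg$ be a finite-dimensional complex simple Lie algebra and let $\cB$ be its Artin group.
\begin{enumerate}
\item The De Concini--Kac--Procesi action of $\cB$ on $G^{*}$ is faithful.
\item Lusztig's action of $\cB$ on $U_{v}(\fg)$ is faithful.
\end{enumerate}
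\end{theorem}
\begin{proof}
By Theorem \ref{theorem:DKP}, (1) implies (2). Let $K$ be the kernel of the action on $G^{*}$. By (\ref{eqn:center}), $T_{\Delta^{2k}}$ multiplies the non-zero function $(v_{i}-v_{i}^{-1})\mathsf{E}_{i}\in\C[G^{*}]$ by $\mathsf{K}_{i}^{-2k}$, which is non-constant for $k\neq0$. So $K\cap\langle\Delta^{2}\rangle=1$. By Lemma \ref{lemma:normal} it suffices to show that $K$ is abelian.

Fix a real number $q>1$. Let $\bn$ be the positive chain with parameters $\bq$ and $n_{0}=1$, and let $\bF=(n_{k}B_{+})$. Choose $h\in H$ with $\alpha_{i}(h)=q^{-2N}$ for all $i$. Then $hy_{i}(c)h^{-1}=y_{i}(q^{2N}c)$, so (\ref{eqn:parameter}) gives $n_{k+2}=n_{2}hn_{k}h^{-1}$ for all $k$. Thus $(Q,\bF)$ is a periodic chain, where $Q=n_{2}h$.

No root takes the value $1$ on $h$. Hence $Q$ is conjugate to $h$, and it is regular semisimple. As $G$ is simply connected, the centralizer of $Q$ is a maximal torus.

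Let $\beta,\beta'\in K$. By Corollary \ref{cor:periodic} there are elements $c,c'$ of this torus with $\bF\beta=c\bF$ and $\bF\beta'=c'\bF$. The actions of $G$ and $\cB$ commute, so
\[ \bF\beta\beta'=cc'\bF=c'c\bF=\bF\beta'\beta. \]
The map $n\mapsto nB_{+}$ is injective on $U_{-}$, so $\bn\beta\beta'=\bn\beta'\beta$. Therefore $t_{p}^{\beta\beta'}(\bq)=t_{p}^{\beta'\beta}(\bq)$ for all $p$. This holds for every $q>1$, so it is an equality of rational functions. Theorem \ref{theorem:D} now gives $\beta\beta'=\beta'\beta$.
\end{proof}

Lusztig's operators also define an action of $\cB$ on each finite-dimensional $U_{v}(\fg)$-module $V$ of type 1, and $T_{\beta}(uz)=T_{\beta}(u)T_{\beta}(z)$ for $u\in U_{v}(\fg)$ and $z\in V$ \cite{lu1}.

\begin{corollary}
\label{cor:module}
Every non-trivial braid acts by a non-scalar operator on some finite-dimensional simple $U_{v}(\fg)$-module.
\end{corollary}
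\begin{proof}
Suppose that $\beta$ acts by a scalar on every finite-dimensional simple module of type 1. Then for each $u\in U_{v}(\fg)$ the element $T_{\beta}(u)-u$ annihilates all these modules. An element with this property is zero \cite[5.11]{jan}. Hence $\beta=1$ by Theorem \ref{theorem:Q}.
\end{proof}

\end{document}
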